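\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\di{\partial}
\def\dib{\bar\partial}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\Nu{\mathcal N}
\def\J{\mathcal J}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title[The sharp Sobolev range for a given index]{The sharp Sobolev range of the Bergman projection for a given Diederich-Fornaess index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
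On a smooth bounded pseudoconvex domain of $\C^2$ with Diederich-Fornaess index $\delta<1$, the Bergman projection and the $\dib$-Neumann operator are $H^s$-regular for
$0\le s<\frac{\max\{\delta,\,3\delta-1\}}{2(1-\delta)}$.
We prove this, and we show by examples that the bound is optimal for every $\delta$. The same range holds in $\C^n$ for the $\dib$-Neumann operator in degree $n-1$. In all degrees $k\ge q$ on a $q$-pseudoconvex domain we obtain $s\le\frac{\delta}{2(1-\delta)}$; for $q=1$ this is optimal in each fixed dimension $n$ when $\delta\le1-\frac1n$. No bound on the defining functions is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Let $D\subset\subset\C^n$ be smooth and pseudoconvex. We write $B_k$ for the Bergman projection and $N_k$ for the $\dib$-Neumann operator on $(0,k)$-forms, and call an operator $H^s$-regular if it is continuous on the Sobolev space $H^s(D)$. Boas and Straube \cite{BS91} obtained regularity for every $s$ from a plurisubharmonic defining function. In general there is only a defining function $\rho$ such that $-(-\rho)^\delta$ is plurisubharmonic for some $\delta>0$ \cite{DF77a}. The supremum of these exponents is the Diederich-Fornaess index of $D$. The regularity that the index guarantees is measured by
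\begin{multline*}
s_n(\delta)=\sup\{s:\ B_0\text{ is $H^s$-regular on every smooth bounded}\\
\text{pseudoconvex domain of $\C^n$ with index}\ge\delta\}.
\end{multline*}
Berndtsson and Charpentier \cite{BC00} proved regularity for $s<\frac\delta2$. The worm domain with parameter $\beta$ has index $\frac\pi{2\beta}$ by Liu \cite{L19}, and its projection is irregular for $s\ge\frac\pi{2\beta-\pi}$ by Barrett \cite{B92}. Hence
\begin{equation}\label{known}
\frac\delta2\le s_2(\delta)\le\frac\delta{1-\delta}.
\end{equation}

Kohn \cite{K99} reached large values of $s$ by combining the index with bounds on $\rho$; see also Harrington \cite{H11}. Pinton and Zampieri \cite{PZ14} extended Kohn's theorem to forms on $q$-pseudoconvex domains. They require $1-\delta$ to be below a constant $\mathcal E_{s,g}$, which is exponentially small in $s$ and depends on the diameter of $D$ and on the ratio $g$ of $\rho$ to a normalized defining function. Following work of Liu \cite{L22}, Liu and Straube \cite{LS} dispensed with the bounds on $\rho$ when the index is $1$ and the Levi eigenvalues are comparable. In particular, index $1$ implies regularity for all $s$ in $\C^2$.

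Our main result, Theorem~\ref{main}, closes the gap in \eqref{known}:
\begin{equation}\label{s2}
s_2(\delta)=
\begin{cases}
\dfrac{\delta}{2(1-\delta)}&\text{if }0<\delta\le\frac12,\\[3mm]
\dfrac{\delta}{1-\delta}-\dfrac12&\text{if }\frac12\le\delta<1.
\end{cases}
\end{equation}
Thus the upper bound supplied by the worm is never the right one. The regularity statement holds in $\C^n$ for $B_{n-2}$ and $N_{n-1}$. In the full setting of \cite{PZ14} we replace the condition involving $\mathcal E_{s,g}$ by $s\le\frac\delta{2(1-\delta)}$, and we show that
\begin{equation}\label{sn}
s_n(\delta)=\frac\delta{2(1-\delta)}\qquad\text{if }\delta\le1-\frac1n.
\end{equation}
For $n\ge3$ and $\delta>1-\frac1n$ we obtain only upper and lower bounds (Remark~\ref{open}).

Put $c=\frac\delta{1-\delta}$. In Section~\ref{S2} we attach to the boundary an open interval $I_q\ni0$ and prove regularity when $2s$ is less than its length. The interval is defined by the inequalities on the D'Angelo form through which Liu \cite{L19}, Yum \cite{Y} and Adachi-Yum \cite{AY} describe the Diederich-Fornaess and Steinness indices. The index gives $[0,c)\subset I_q$. In Section~\ref{S3} we use a degenerate heat equation on $bD$ to show that, for $c>1$, the interval $I_{n-1}$ must then contain all of $(1-c,c)$. This explains the second line of \eqref{s2}. Section~\ref{S4} contains the examples. They are pieces of flat ball bundles over a curve with many handles, and the leaves in their boundary branch like a tree. Section~\ref{S5} combines these results.

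Several tools are borrowed. The use of weights whose Hessian dominates their gradient comes from \cite{DoF83} and \cite{BC00}, and the role of the D'Angelo form in commutators from \cite{BS91} and \cite{BS93}. The gradient estimate in Section~\ref{S3} is an instance of Bernstein's method. Flat disc bundles are a classical source of examples \cite{DO85}. We close them up in the way the worm is closed up in \cite{DF77b}, and we detect irregularity by a version of the scaling argument of \cite{B92}.

\section{Twisted complexes and $H^s$-regularity}\label{S2}
Let $D\subset\subset\C^n$ be smooth, with a defining function $r$ equal to the signed distance near $bD$. Subscripts $j,\bar j$ on defining functions denote derivatives. Let $\lambda$ be the Levi form of $r$ on $T^{1,0}bD$, and $\Nu_p$ its kernel at $p$. We fix $1\le q\le n-1$ and assume that $D$ is \emph{$q$-pseudoconvex}: the sum of the $q$ smallest eigenvalues of $\lambda$ is non-negative. A Hermitian form $h$ acts on $(0,k)$-forms by $h(v,v)=\sum'_K\sum_{ij}h_{i\bar j}v_{iK}\bar v_{jK}$.

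For a smooth $(1,0)$-form $\gamma=\sum\gamma_jdz_j$, let $\iota_\gamma$ be the adjoint of $\bar\gamma\wedge$, and let $\Theta_\gamma$ be the Hermitian form with matrix $\frac12(\di_{\bar z_j}\gamma_i+\di_{z_i}\bar\gamma_j)$. Note that $|\iota_\gamma v|^2=(\gamma\otimes\bar\gamma)(v,v)$. The restriction of $\Theta_\gamma$ to $\Nu_p$ vanishes if $\gamma$ is a multiple of $\di r$ or of $r$. So it depends only on the restriction of $\gamma$ to $T^{1,0}bD$.

For a defining function $\rho$ we set, near $bD$,
\[
N_\rho=\frac{\sum_k\rho_{\bar k}\di_{z_k}}{\sum_k|\rho_k|^2},\qquad
\omega_\rho=-\sum_{jk}\rho_{j\bar k}\bar N_\rho^k\,dz_j.
\]
Up to sign, $\omega_\rho$ is the D'Angelo $(1,0)$-form. Differentiation gives
\begin{equation}\label{gauge}
\omega_{e^{-h}\rho}=\omega_\rho+\di h\qquad\text{on }T^{1,0}bD.
\end{equation}
We write $N_r=\di_r-iT$ and $L_j=\di_{z_j}-r_jN_r$. The real unit field $T$ is tangent to the level sets of $r$. Tangent vectors orthogonal to $T$ are called \emph{horizontal}. For horizontal fields $X$ on $bD$ put $\alpha(X)=\langle[X,T],T\rangle$. For a section $L$ of $T^{1,0}bD$ we have $\alpha(\bar L)=\di r([\bar L,N_r])=\overline{\omega_r(L)}$. We fix a smooth $(1,0)$-form $\omega$ on $\bar D$ such that, on $bD$, $\omega(N_r)=0$ and $\omega=\omega_r$ on $T^{1,0}bD$.

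\begin{Def}
A \emph{twist} is a pair $\gamma=(a,g)\in\R\times C^\infty(\bar D,\R)$. The same letter denotes the form $a\omega+\di g$. The twist is \emph{admissible} if
\begin{equation}\label{adm}
\tr_V(\Theta_\gamma-\gamma\otimes\bar\gamma)>0
\end{equation}
for all $p\in bD$ and all $q$-dimensional subspaces $V\subset\Nu_p$. We denote by $I_q$ the set of those $a$ for which some $(a,g)$ is admissible.
\end{Def}

The left side of \eqref{adm} is concave in $\gamma$, and $(0,\epsilon|z|^2)$ is admissible for small $\epsilon>0$. Hence $I_q$ is an open interval containing $0$, and $t\gamma$ is admissible for $0<t\le1$ whenever $\gamma$ is. By the same concavity,
\begin{equation}\label{weak}
\text{if $(a,g)$ satisfies \eqref{adm} with $\ge$, then $ta\in I_q$ for $0\le t<1$.}
\end{equation}

\begin{Thm}\label{interval}
Let $D$ be $q$-pseudoconvex, and let $2s\ge0$ be less than the length of $I_q$. Then $B_{k-1}$ and $N_k$ are $H^s$-regular for $q\le k\le n$.
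\end{Thm}

We need two lemmas. Throughout, $k\ge q$, and $\D_k$ is the space $\Dom\dib\cap\Dom\dib^*$ in degree $k$, with squared norm $Q(v,v)=\|\dib v\|^2+\|\dib^*v\|^2$. For smooth $v\in\D_k$ we have the basic identity
\begin{multline}\label{basic}
\|(\dib+\tfrac12\bar\gamma\wedge)v\|^2+\|(\dib^*+\tfrac12\iota_\gamma)v\|^2\\
=\sum_j\|(\di_{\bar z_j}+\tfrac12\bar\gamma_j)v\|^2+\int_D\Theta_\gamma(v,v)+\int_{bD}\lambda(v,v).
\end{multline}
Its usual proof (\cite{Ho65}, \cite{S10}) does not need $\gamma$ to be exact, since it uses only $[\di_{z_i}-\frac12\gamma_i,\di_{\bar z_j}+\frac12\bar\gamma_j]=(\Theta_\gamma)_{i\bar j}$. The boundary term is non-negative, and smooth forms are dense in $\D_k$. Taking $\gamma=0$ and $\gamma=\epsilon\di|z|^2$, we see that $Q$ controls $\|v\|^2$, all $\|\di_{\bar z_j}v\|^2$ and the boundary term. It also controls the $H^1$ norm on compact subsets of $D$.

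On a collar of $bD$ we translate forms along the normals and multiply by the square root of the Jacobian. This identifies them unitarily with $r$-dependent sections of a bundle $\mathcal T\oplus(\dib r\wedge\mathcal T)$ over $bD$, where $\mathcal T$ consists of the tangential forms. We choose a metric connection $\nabla$ on $\mathcal T$ that preserves degrees, use it on both summands, and put $\Lambda=(1+\nabla^*\nabla)^{1/2}$. Then $\Lambda$ commutes with $\di_r$ and with $\dib r\wedge$.

\begin{Lem}\label{compact}
Let $v_i\to0$ weakly in $\D_k$.

{\rm(i)} If $h$ is a continuous Hermitian form on $\bar D$ with $\tr_Vh>0$ for all $V$ as in \eqref{adm}, then $\int_Dh(v_i,v_i)\ge\epsilon\|v_i\|^2-o(1)$ for some $\epsilon>0$.

{\rm(ii)} Let $A$ be a classical tangential pseudodifferential operator of order $0$ on the collar. If its principal symbol vanishes at the covectors of $bD$ that annihilate the horizontal vectors, then $\|Av_i\|\to0$.
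\end{Lem}
\begin{proof}
(i) Consider the smooth matrix functions $S$ such that $\|Sv\|^2_{L^2(bD)}\lesssim Q(v,v)$. Since $\|u\|_{1/2}\lesssim\|u\|_{L^2(bD)}+\|\Delta u\|_{-1}$ and $\|\Delta u\|_{-1}\lesssim\sum\|\di_{\bar z_j}u\|$, each of them satisfies $\|Sv_i\|\to0$. By \eqref{basic}, they include $r$, the projection on the normal component, and the endomorphism which $\lambda$ induces on tangential forms.

They also include cut-offs supported where $\lambda(L,L)<0$ for some tangential $(1,0)$-field $L$. This follows from the integration by parts formula
\[
\|Lu\|^2=\|\bar Lu\|^2+\int_{bD}\lambda(L,L)|u|^2+O\Big(\|u\|\big(\|u\|+\|Lu\|+\sum\|\di_{\bar z_j}u\|\big)\Big).
\]
Thus, if a form $v\ne0$ at a point $p$ is annihilated by every $S$, then $p\in bD$, $\lambda_p\ge0$, $v$ is tangential and $\lambda(v,v)=0$. All the vectors $\sum_jv_{jK}\di_{z_j}$ then lie in $\Nu_p$, and $h(v,v)>0$ because $k\ge q$. By compactness, $h(v,v)+\sum|S_jv|^2\ge\epsilon|v|^2$ on $\bar D$ for finitely many suitable $S_j$.

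(ii) Since $\di_r=\bar N_r-iT$, the forms $\Lambda^{-1}v_i$ are bounded in $H^1$ of the collar. Hence they tend to $0$ in $L^2$, and
$\|\Lambda^{-1}\bar L_jv_i\|^2\lesssim\|\bar L_jv_i\|\,\|\Lambda^{-1}v_i\|\to0$.
The principal symbols of $\Lambda^{-1}L_j$ and $\Lambda^{-1}\bar L_j$ have the same modulus, so $\|\Lambda^{-1}L_jv_i\|\to0$ as well. Modulo order $-1$, $A$ is a combination of $r$, $\Lambda^{-1}L_j$ and $\Lambda^{-1}\bar L_j$ with coefficients of order $0$.
\end{proof}

Let $0\le\chi(r)\le1$ be a cut-off in the collar, equal to $1$ near $bD$. Put $E_x=\Lambda^{x\chi(r)}$ on the collar and $E_x=\mathrm{Id}$ elsewhere. These operators form a group, act on distributions in $D$, and are self-adjoint in $L^2$. For a twist $\gamma=(a,g)$ we define
\[
F_\gamma=e^{g/2}E_{a/2},\qquad d_\gamma=F_\gamma^{-1}\dib F_\gamma,
\]
where $d_\gamma$ has its maximal domain in $L^2$. Then $d_\gamma^2=0$. Let $Z_\gamma=\ker d_\gamma$, and let $P_\gamma$ be the orthogonal projection on $Z_\gamma$.

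\begin{Lem}\label{complex}
For all twists $\gamma,\gamma'$ and all $k\ge q$:

{\rm(i)} $\Dom d_\gamma\cap\Dom d_{\gamma'}^*=\D_k$ in degree $k$, and the operators $d_\gamma-\dib-\frac12\bar\gamma\wedge$ and $d_\gamma^*-\dib^*-\frac12\iota_\gamma$ are compact from $\D_k$ to $L^2$.

{\rm(ii)} $\|d_\gamma v\|^2+\|d_\gamma^*v\|^2\simeq Q(v,v)$ on $\D_k$. In particular $d_\gamma$ is exact in degree $k$.

{\rm(iii)} In degrees $\ge q-1$, $P_{t\gamma}$ is norm continuous in $t\in\R$.
\end{Lem}
\begin{proof}
(i) Let $x=a/2$. On the collar, modulo order $0$,
\[
\dib=\dib r\wedge(\di_r+iT)+\sum_jd\bar z_j\wedge\bar L_j.
\]
Hence $d_\gamma-\dib$ is the sum of a bounded operator, which commutes with functions of $r$, and of the interior term $x\chi'\,\dib r\wedge\log\Lambda$.

Let $v\in\Dom d_\gamma\cap\Dom d^*_{\gamma'}$. Then $\dib$ and its formal adjoint send $v$ into $H^{-1/2}_{\rm loc}(D)$. By ellipticity $v\in H^{1/2}_{\rm loc}$, so the logarithmic terms are in $L^2$ and $v\in H^1_{\rm loc}$. The elements of $\D_k$ are also in $H^1_{\rm loc}$. Near $bD$ the perturbations are bounded and do not change the domains. A cut-off in $r$ now gives the equality of domains.

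For compactness, all interior terms are harmless by Rellich's lemma. Along the covectors described in Lemma~\ref{compact}(ii), $|\xi|-|\langle\xi,T\rangle|$ vanishes to second order. So for a tangential field $Y$, the principal symbol of $\Lambda^{-x}[Y,\Lambda^x]$ at these covectors is $x\langle[Y,T],T\rangle$. This is $0$ for $Y=T$ and $x\overline{\omega(L_j)}$ for $Y=\bar L_j$. The principal symbol of $\Lambda^{-x}[d\bar z_j\wedge,\Lambda^x]\bar L_j$ vanishes there. Therefore Lemma~\ref{compact}(ii) applies near $bD$ to $d_\gamma-\dib-\frac12\bar\gamma\wedge$ and to its adjoint.

(ii) By (i) and the open mapping theorem, it suffices to prove $\|v\|\lesssim\|d_\gamma v\|+\|d_\gamma^*v\|$. This estimate says that the complex is exact in degree $k$ and has closed range in degree $k+1$. So it is a property of the $\dib$-complex on the space $F_\gamma L^2$. That space does not change if we change $g$, or replace $\Lambda$ by $\Lambda_R=(1+R^{-2}\nabla^*\nabla)^{1/2}$ with $R\ge1$.

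We use $\Lambda_R$ and Kohn's weight $g=t|z|^2$ \cite{K73}. By \eqref{basic}, the quantity $\|d_{(0,g)}v\|^2+\|d^*_{(0,g)}v\|^2$ is at least $t\|v\|^2$, and hence also at least $C_t^{-1}Q(v,v)$. By the calculus with the parameter $R$, the operator $\Lambda_R^{-y}[A,\Lambda_R^y]$ has norm $O(1)$ if $A$ is a tangential differential operator of order $1$, and $O(R^{-1})$ if it has order $0$, uniformly for $|y|\le|x|$. Also $0\le\log\Lambda_R\le R^{-1}\Lambda$. Thus
\[
\|(d_\gamma-d_{(0,g)})v\|+\|(d_\gamma^*-d^*_{(0,g)})v\|\le C\|v\|+C_tR^{-1}Q(v,v)^{1/2},
\]
with $C$ independent of $t$ and $R$. We choose $t$ large, and then $R$ large.

(iii) The formula $\Lambda^{-x}[A,\Lambda^x]=\int_0^x\Lambda^{-y}[A,\log\Lambda]\Lambda^y\,dy$ shows that $d_{t\gamma},d^*_{t\gamma}:\D_k\to L^2$ are norm continuous in $t$. For $u$ of degree $k-1$ we have $u-P_{t\gamma}u=d_{t\gamma}^*w$, where $w\in\D_k$ solves
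\[
(d_{t\gamma}w,d_{t\gamma}v)+(d^*_{t\gamma}w,d^*_{t\gamma}v)=(u,d^*_{t\gamma}v)\qquad\text{for all }v\in\D_k.
\]
By (ii) this problem is coercive, so its solution operator is continuous in $t$. In degree $n$, $P_{t\gamma}$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interval}]
Choose admissible twists $\gamma_j=(a_j,g_j)$, $j=1,2$, with $a_2-a_1=2s$, and put $\beta=\gamma_1+\gamma_2$. We treat two cases together:
\[
\text{(1)}\quad(\beta_0,\beta_1,\beta_2)=(\gamma_1,\gamma_2,0),\qquad\qquad
\text{(2)}\quad(\beta_0,\beta_1,\beta_2)=(0,\gamma_1,\gamma_2).
\]
In both, $\beta=\beta_0+\beta_1+\beta_2$. Let $\gamma_\pm=\beta_0\pm(\beta_1-\beta_2)$, and write $d_\pm,Z_\pm,P_\pm$ for the corresponding objects.

\noindent{\bf(a)} Let $v_i\to0$ weakly in $\D_k$. We claim that
\begin{equation}\label{key}
d_\beta v_i=0\ \text{ and }\ (d_+^*v_i,d_-^*v_i)\to0\quad\Longrightarrow\quad\|d_+^*v_i\|\to0.
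\end{equation}
By \eqref{basic} and Lemma~\ref{complex}(i),
\begin{align*}
\int_D\Theta_\beta(v_i,v_i)&\le\|d_\beta^*v_i\|^2+o(1)\le2\|d^*_{\beta_0}v_i\|^2+\tfrac12\|\iota_{\beta_1+\beta_2}v_i\|^2+o(1),\\
2\Re(d_+^*v_i,d_-^*v_i)&=2\|d^*_{\beta_0}v_i\|^2-\tfrac12\|\iota_{\beta_1-\beta_2}v_i\|^2+o(1).
\end{align*}
Subtracting and using the parallelogram law, we get
\[
\int_D(\Theta_\beta-\beta_1\otimes\bar\beta_1-\beta_2\otimes\bar\beta_2)(v_i,v_i)\le o(1).
\]
In both cases the Hermitian form on the left is at least $\sum_j(\Theta_{\gamma_j}-\gamma_j\otimes\bar\gamma_j)$. Lemma~\ref{compact}(i) gives $\|v_i\|\to0$. The second relation above then gives $\|d^*_{\beta_0}v_i\|\to0$, and \eqref{key} follows.

\noindent{\bf(b)} We show that $P_+:Z_-\to Z_+$ is Fredholm of index $0$ in every degree $\ge q-1$, first in case (1) and then in case (2). Degree $n$ is trivial, so let the degree be $k-1$ with $q\le k\le n$.

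We may use that $P_+:Z_\beta\to Z_+$ is Fredholm in degree $k$. Indeed, in case (1) it is the identity. In case (2) it is the projection from $Z_{\gamma_1+\gamma_2}$ to $Z_{\gamma_1-\gamma_2}$, which is the adjoint of the operator treated in case (1).

For $u\in Z_-$, Lemma~\ref{complex}(ii) gives $u-P_+u=d_+^*w$, where $w\in Z_+$ has degree $k$ and depends continuously on $u$. For $u$ in a closed subspace of finite codimension we can write $w=P_+v$, where $v\in Z_\beta$ depends linearly and continuously on $u$. Since $v-w\perp Z_+$, we have $d_+^*(v-w)=0$. Hence $v\in\D_k$ and $d_+^*v=u-P_+u$. By the closed graph theorem, $u\mapsto v$ is continuous into $\D_k$.

Suppose that $P_+|_{Z_-}$ has infinite-dimensional kernel or non-closed range. Then that subspace contains an orthonormal sequence $u_i$ with $P_+u_i\to0$. The corresponding $v_i$ tend weakly to $0$ in $\D_k$. Since $d_-u_i=0$,
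\[
(d_+^*v_i,d_-^*v_i)=-(P_+u_i,d_-^*v_i)\to0.
\]
Now \eqref{key} yields $u_i\to0$, which is absurd. So $P_+|_{Z_-}$ is semi-Fredholm.

The same holds with $t\gamma_1,t\gamma_2$ in place of $\gamma_1,\gamma_2$ for $0<t\le1$, and for $t=0$ the operator is the identity. By Lemma~\ref{complex}(iii), the spaces $Z_{t\gamma_\pm}$ can be identified with fixed spaces by norm continuous families of unitary operators. The index is therefore constant in $t$, and it equals $0$.

\noindent{\bf(c)} We stay in case (2), where $\gamma_-=-\gamma_+$. The operator $F=F_{\gamma_+}$ is bounded and injective, its range is $\mathcal H=E_{-s}L^2$, and $F^*=F_{\gamma_-}^{-1}$. Thus $\dib F=Fd_+$ and $F^*\dib=d_-F^*$. It follows that
\[
FZ_+\subset\ker\dib,\qquad FZ_-^\perp\subset(\ker\dib)^\perp,\qquad Fd_-^*\subset\dib^*F.
\]
In particular $Z_+\cap Z_-^\perp=0$. So $P_-:Z_+\to Z_-$ is injective, and by (b) it is bijective. This means that $L^2=Z_+\oplus Z_-^\perp$. Applying $F$, we find
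\[
B_j\mathcal H=FZ_+\subset\mathcal H,\qquad(\mathrm{Id}-B_j)\mathcal H=FZ_-^\perp\qquad(j\ge q-1).
\]
By Lemma~\ref{complex}(ii), for $k\ge q$ every element of $B_k\mathcal H$ is $\dib$ of an element of $(\mathrm{Id}-B_{k-1})\mathcal H$, and every element of the latter space is $\dib^*$ of an element of the former. Solving these equations in succession for $B_kf$ and for $f-B_kf$, we obtain $N_k\mathcal H\subset\mathcal H$.

Finally let $f\in H^s\subset\mathcal H$, and let $u$ be $f-B_{k-1}f$ or $N_kf$, according to the degree of $f$. Then $\Delta u\in H^{s-2}(D)$, and $u$ has $s$ tangential derivatives in $L^2$ near $bD$. These two facts imply $u\in H^s(D)$, by interior regularity and by partial hypoellipticity at a non-characteristic boundary \cite[Theorem B.2.9]{Ho85}. The closed graph theorem completes the proof.
\end{proof}

\section{A heat equation at the boundary}\label{S3}
In this section $q=n-1$. Condition \eqref{adm} then concerns the compact set $W=\{p\in bD:\lambda_p=0\}$, and it becomes a linear inequality for $e^{-g}$.

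We regard $\alpha$ as a horizontal vector field. Let $\nabla_H$ be the horizontal part of the gradient on $bD$. For a horizontal field $Y$ put $\dv_HY=\sum\langle\nabla_{e_i}Y,e_i\rangle$, where $\nabla$ is now the Euclidean derivative and $(e_i)$ is an orthonormal horizontal frame. Define
\[
A_af=(\dv_H-a\,\alpha\,\cdot)(\nabla_H-a\alpha)f.
\]
Let $X_1,\dots,X_{2n}$ be the horizontal projections of the real coordinate fields. We write $Xu$ and $X^2u$ for the collections $(X_iu)$ and $(X_iX_ju)$.

\begin{Lem}\label{linear}
{\rm(i)} $a\in I_{n-1}$ if and only if some positive $f\in C^\infty(bD)$ satisfies $A_af<0$ on $W$.

{\rm(ii)} The formal adjoint of $A_a$ in $L^2(bD)$ is $A_{1-a}$.

{\rm(iii)} $TA_au=A_{a+1}Tu+O(|X^2u|+|Xu|+|u|)$.
\end{Lem}
\begin{proof}
(i) Let $\gamma=(a,g)$ and $Y=a\alpha+\nabla_Hg$. In \eqref{adm} we may discard the normal component of the form $\gamma$, so that $\gamma+\bar\gamma$ is dual to $Y$ along $bD$. On $W$ the trace in \eqref{adm} is then $\frac14(\dv_HY-|Y|^2)$, which equals $-\frac14e^gA_ae^{-g}$.

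(ii) The divergence on $bD$ of a horizontal field $Y$ is $\dv_HY+\langle[T,Y],T\rangle=\dv_HY-\alpha\cdot Y$. Hence
\[
A_a=-\big(\nabla_H-(1-a)\alpha\big)^*\big(\nabla_H-a\alpha\big).
\]

(iii) With $\alpha_i=\alpha(X_i)$ we have $A_a=\sum(X_i-a\alpha_i+\dv_HX_i)(X_i-a\alpha_i)$. It remains to use twice that $TX_i-(X_i-\alpha_i)T$ is a horizontal field.
\end{proof}

\begin{Pro}\label{heat}
If $a+1$ and $1-a$ belong to $I_{n-1}$, then so does $a$.
\end{Pro}
\begin{proof}
Put $\mathcal A_b=A_b-K|\lambda|^2$. Parts (ii) and (iii) of Lemma~\ref{linear} remain true for these operators. By part (i), if $K$ is large there are positive smooth functions $f_1,f_2$ and a constant $\kappa>0$ such that, on all of $bD$,
\[
\mathcal A_{a+1}f_1\le-2\kappa f_1,\qquad\mathcal A_{1-a}f_2\le-\kappa f_2.
\]
Let $u$ solve $\di_tu=\mathcal A_au$ on $[0,\infty)\times bD$, with $u(0,\cdot)=1$. The operator is a sum of squares of smooth real fields plus real terms of lower order, on a closed manifold. So the Feynman-Kac formula, applied to a smooth stochastic flow \cite{Ku90}, provides a smooth positive solution. We claim that $u\to0$ uniformly as $t\to\infty$.

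\noindent{\bf(a)} By Lemma~\ref{linear}(ii), $\frac d{dt}\int uf_2\le-\kappa\int uf_2$. Thus
\begin{equation}\label{L1}
\|u(t)\|_{L^1(bD)}\le Ce^{-\kappa t}.
\end{equation}

\noindent{\bf(b)} Write $f_1^{-1}\mathcal A_{a+1}f_1=\mathcal L-V$ as operators. Here $\mathcal L=\sum X_i^2+X_0$ with $X_0$ horizontal, and $V\ge2\kappa$ is a function. Put $\mathcal P=\di_t-\mathcal L$ and $w=Tu/f_1$. By Lemma~\ref{linear}(iii),
\[
\mathcal Pw=-Vw+O(|X^2u|+|Xu|+|u|).
\]
Next, $\mathcal A_a-\mathcal L$ is a horizontal operator of first order. Moreover $[X_j,X_i^2]=2X_i[X_j,X_i]+[[X_j,X_i],X_i]$, and every tangent field is a combination of $T$ and the $X_i$. Therefore
\[
\mathcal PX_ju=O(|X^2u|+|Xw|+|w|+|Xu|+|u|),\qquad\mathcal Pu=O(|Xu|+|u|).
\]
Using $\mathcal P(\phi^2)=2\phi\mathcal P\phi-2|X\phi|^2$, we obtain
\begin{align*}
\mathcal P(w^2)&\le-3\kappa w^2-2|Xw|^2+C(|X^2u|^2+|Xu|^2+u^2),\\
\mathcal P(|Xu|^2)&\le-|X^2u|^2+C|Xu|(|Xw|+|w|)+C(|Xu|^2+u^2),\\
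\mathcal P(u^2)&\le-|Xu|^2+Cu^2,
\end{align*}
with $C$ independent of $t$. Let $G=w^2+C|Xu|^2+K_1u^2$. In $\mathcal PG$ the terms $|X^2u|^2$ cancel, and the mixed term is at most $|Xw|^2+\kappa w^2+C'|Xu|^2$. So for large $K_1$,
\begin{equation}\label{G}
\mathcal PG\le-2\kappa G+C''u^2.
\end{equation}

\noindent{\bf(c)} Let $M(t)=\max_{bD}G(t,\cdot)$. Since $G$ dominates the square of the full gradient of $u$, we have $\max u^2\le\epsilon M+C_\epsilon\|u\|_{L^1}^2$ for every $\epsilon>0$. At a maximum point of $G(t,\cdot)$ we have $\mathcal LG\le0$. Hence \eqref{L1} and \eqref{G} give
\[
M'\le-\kappa M+Ce^{-2\kappa t}\qquad\text{for almost every }t.
\]
Thus $M(t)\to0$, which proves the claim.

Choose $t_0$ with $u(t_0,\cdot)<1$, and put $f=\int_0^{t_0}u\,dt$. Then $f$ is smooth and positive, and $\mathcal A_af=u(t_0,\cdot)-1<0$. On $W$ this reads $A_af<0$.
\end{proof}

\begin{Cor}\label{reflect}
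If $c>1$ and $[0,c)\subset I_{n-1}$, then $(1-c,c)\subset I_{n-1}$.
\end{Cor}
\begin{proof}
Let $1-c<a<0$. Then $1-a\in(1,c)$, while $a+1$ lies in $[0,1)$ or again in $(1-c,0)$. We apply Proposition~\ref{heat} and induction on $\lceil-a\rceil$.
\end{proof}

\section{Truncated ball bundles}\label{S4}
\begin{Pro}\label{example}
Let $n\ge2$, $c>0$ and $s>\max\{\frac c2,\,c-\frac{n-1}2\}$. There is a smooth bounded pseudoconvex domain $D\subset\C^n$ on which $B_0$ is not $H^s$-regular, and which has a defining function $\rho$ with
\begin{equation}\label{DFb}
\Theta_{\omega_\rho}\ge c\,\omega_\rho\otimes\bar\omega_\rho\qquad\text{on $\Nu_p$ for all }p\in bD.
\end{equation}
\end{Pro}
We construct $D$ in steps (a)--(d). In (e) we show that positive harmonic functions on a leaf of $bD$ cannot decay fast. In (f) we show that $H^s$-regularity would produce one that does.

\begin{proof}
Put $d=n-1$ and $\theta=\min\{c,d\}$, so that $2s>2c-\theta$. Let $L$ be a large parameter. In (a), (b) and (e), the constants $C,\kappa$ and the implied constants do not depend on $L$.

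\noindent{\bf(a)} \emph{The holonomy.} Let $\mathbb B\subset\C^d$ be the unit ball and $S$ its boundary. For an automorphism $\phi$ of $\mathbb B$ define $\J_\phi$ by $1-|\phi(\zeta)|^2=\J_\phi(\zeta)(1-|\zeta|^2)$. Take a maximal set $\xi_1,\dots,\xi_m\in S$ with $|1-\langle\xi_i,\xi_j\rangle|\ge L^{-\theta/d}$ for $i\neq j$. The sets $\{|1-\langle\cdot,\xi\rangle|<t\}$ are the balls of a quasi-metric on $S$, and their measure is $\simeq t^d$ \cite[Section 5.1]{R80}. Hence
\begin{equation}\label{count}
m\simeq L^\theta,\qquad\#\{j:|1-\langle\zeta,\xi_j\rangle|\le t\}\lesssim1+L^\theta t^d\quad(\zeta\in S).
\end{equation}
Choose $a_j$ within $L^{-2}$ of $(1-L^{-1})\xi_j$, and let $\phi_j$ be the standard involution of $\mathbb B$ which exchanges $0$ and $a_j$.

We can arrange that no nonempty reduced word in the involutions $\phi_j$ is the identity. Indeed, each such relation is a real analytic condition on $(a_j)\in\mathbb B^m$. It fails when the $a_j$ are very close to distinct boundary points, because $\phi_j$ then maps the complement of a small neighborhood of the $j$-th point into that neighborhood. We may then fix $\zeta_0\in S$ which is not fixed by any of these countably many words.

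On $S$ we have
\[
\J_{\phi_j}(\zeta)=\frac{1-|a_j|^2}{|1-\langle\zeta,a_j\rangle|^2}\simeq\frac{L^{-1}}{(L^{-1}+|1-\langle\zeta,\xi_j\rangle|)^2}.
\]
For $t=2^k/L\le4$, $k\ge0$, the count in \eqref{count} is $O(2^{k\theta})$. Put $f_j=1+\J_{\phi_j}^c$. Summing over $k$ gives
\begin{equation}\label{sum}
\sum_jf_j\lesssim m+L^c\sum_{k\ge0}2^{k(\theta-2c)}\lesssim L^c
\end{equation}
on $S$, and hence on $\bar{\mathbb B}$ by plurisubharmonicity. Taking instead a small fixed $t$ in \eqref{count}, we find that
\begin{equation}\label{contract}
\text{for each $\zeta\in S$, at least $m/2$ indices $j$ satisfy }\J_{\phi_j}(\zeta)\le C/L.
\end{equation}

\noindent{\bf(b)} \emph{The base.} Put $\ell=L^c\log^2L$, $\epsilon=e^{-2\ell}$ and $p(x)=(2x)^m-1$. Consider the smooth curve
\[
X=\{(x,y)\in\C^2:\ |x|<\tfrac32,\ y(p(x)-y)=\epsilon^2\}.
\]
Let $x_1,\dots,x_m$ be the roots of $p$. Let $U_j\supset U_j'$ be the discs about $x_j$ of radii $\frac1{2m}$ and $e^{-\ell}$. The set $\{|y|=\epsilon\}\subset X$ consists of $m$ circles $C_j$, and $C_j$ lies over a slit in $U_j'$ on which $p\in[-2\epsilon,2\epsilon]$. These circles separate $X$ into two sheets $X^+=\{|y|>\epsilon\}$ and $X^-=\{|y|<\epsilon\}$. Each sheet is mapped by $x$ biholomorphically onto the slit disc, and $y\mapsto\epsilon^2/y$ exchanges them.

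Let $\Delta^\pm\subset X^\pm$ be the discs $\{|x|\le\frac18\}$. Let $\Sigma_j$ be the part of $X$ over $\{|x|\le1\}\setminus\bigcup_{k\ne j}U_k'$. Let $h_j$ be the harmonic function on $\Sigma_j\setminus\Delta^+$ equal to $1$ on $b\Delta^+$ and to $0$ on $b\Sigma_j$. We claim that for large $L$
\begin{equation}\label{hm}
h_j\ge\kappa/\ell\qquad\text{on }\Delta^-,\qquad\kappa>0.
\end{equation}

Put $g=\ell^{-1}\sum_k\log\frac2{|x-x_k|}$. Then $g>0$, and $g\ge1$ on every $bU_k'$. Outside $\bigcup U_k$ we have $g\le m\ell^{-1}\log(4m)$, which tends to $0$ as $L\to\infty$. We apply the maximum principle three times.

First, on $X^+$ and outside the $U_k'$, we get $h_j\ge\frac{\log(1/|x|)}{\log8}-g$. So $h_j\ge\frac1{10}$ over $bU_j$ in $X^+$.

Second, $|p|\simeq1$ on $bU_j$. Thus, over $bU_j$, we have $|y|\le C$ in $X^+$ and $|y|\le C\epsilon^2$ in $X^-$. On the annulus over $U_j$ this gives $h_j\ge\frac1{40\ell}\log\frac{|y|}{C\epsilon^2}$. Over $bU_j'$ in $X^-$ we have $|y|\simeq\epsilon^2e^\ell/m$, and so $h_j\ge\frac1{50}$ there.

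Third, on $X^-$ and outside the $U_k'$, we get
\[
h_j\ge\frac1{100\,\ell}\Big(\log\Big|\frac{1-\bar x_jx}{x-x_j}\Big|-g\log(4m)\Big).
\]
On $\Delta^-$ the first term in the bracket is at least $\log\frac32$, and the second is $O(m\ell^{-1}\log m)$. This proves \eqref{hm}.

\noindent{\bf(c)} \emph{The bundle.} We glue $X^+\times\mathbb P^d$ to $X^-\times\mathbb P^d$ across $C_j$ by the projective map $\phi_j$. The result is the projectivization of a flat vector bundle $E$ over $X$, and it contains a flat bundle $\mathcal B$ with fiber $\mathbb B$. Its \emph{leaves} are given locally by $\zeta=\text{const}$.

Let $\Xi$ be a smooth, concave, non-decreasing function, with $\Xi(t)=t$ for $t\le\frac12$ and $\Xi$ constant for $t\ge1$. Over either sheet define
\[
\Phi=\frac1\ell\sum_kf_k(\zeta)\log\frac2{|x-x_k|},\qquad
f=\begin{cases}f_j\,\Xi(\Phi/f_j)&\text{if }x\in U_j,\\ \Phi&\text{if }x\notin\bigcup U_j.\end{cases}
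\]
By \eqref{sum}, $\Phi<\frac14$ over $bU_j$ for large $L$. Hence $f$ is smooth. It is positive and superharmonic along the leaves. Over $U_j'$ we have $\Phi\ge f_j$, so that $f=\Xi(1)f_j(\zeta)$. Furthermore
\[
f_j(\zeta)(1-|\zeta|^2)^c=(1-|\zeta|^2)^c+(1-|\phi_j(\zeta)|^2)^c
\]
is invariant under $\phi_j$. Therefore $\rho_0=f^{1/c}(|\zeta|^2-1)$ is a global smooth defining function of $\mathcal B$. It is bounded on $\mathcal B$.

On an open Riemann surface, holomorphic vector bundles and affine bundles are trivial, and Runge's theorem holds \cite{F81}. So $E^*$ has a holomorphic section $\sigma$ whose hyperplane $\{\sigma=0\}$ misses $\bar{\mathbb B}$ over $\Delta^+\cup\Delta^-$. Since the rank is at least $2$, a small generic perturbation makes $\sigma$ nowhere zero as a section. The complement of these hyperplanes is an affine bundle, and we identify it with $X\times\C^d$, with fiber coordinate $w$. Let
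\[
\psi=|x|^2+\eta(|y|^2+|w|^2)-t_0,
\]
where $\eta>0$ and $t_0\in(\frac54,\frac32)$ will be fixed in (e). This function is strictly plurisubharmonic, and $\{\psi\le\frac12\}$ is compact.

A neighborhood of this compact set embeds in $\C^n$. To see this, take a holomorphic vector field $\mathbf v$ of $\C^2$ along $X$ which is transversal to $X$. The map $(z,w)\mapsto(z+\epsilon'w_1\mathbf v(z),w_2,\dots,w_d)$ is such an embedding for small $\epsilon'>0$.

\noindent{\bf(d)} \emph{The domain.} Define
\[
\rho=\rho_0+Ke^{-M/\psi},\qquad D=\{\rho<0\}\subset\mathcal B,
\]
where the exponential is taken to be $0$ for $\psi\le0$. With $h=-\frac1c\log f$ we have, locally, $e^h\rho=|\zeta|^2-1+Ke^{h-M/\psi}$. The complex Hessian of $e^{h-M/\psi}$, divided by this function, is at least
\[
\di\dib h-\di h\otimes\dib h+\frac M{\psi^2}\di\dib\psi+\Big(\frac{M^2}{2\psi^4}-\frac{2M}{\psi^3}\Big)\di\psi\otimes\dib\psi.
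\]
For large $M$ this is positive definite on $\bar{\mathcal B}\cap\{0<\psi\le\frac12\}$. We then take $K$ so large that $\bar D\subset\{\psi<\frac12\}$, and such that $K$ is a regular value of $-\rho_0e^{M/\psi}$ on $\{\psi>0\}$. Thus $D$ is a smooth bounded pseudoconvex open set of $\C^n$, strongly pseudoconvex where $\psi>0$. It has finitely many components, so it suffices to prove the assertions for this open set.

At a boundary point with $\psi\le0$, the functions $\rho$ and $\rho_0$ agree to infinite order, and the Levi kernel is the tangent line to the leaf. The form $\omega_{|\zeta|^2-1}$ vanishes on vectors tangent to the leaves. By \eqref{gauge}, $\gamma=c\,\omega_{\rho_0}$ pulls back to $-\di\log f$ on each leaf of $b\mathcal B$. Since $\Theta_\gamma(Y,Y)=\Re d\gamma(\bar Y,Y)$, we may compute on the leaf, where
\[
\Theta_\gamma-\gamma\otimes\bar\gamma=-f^{-1}\di\dib f\ge0.
\]
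This proves \eqref{DFb}.

\noindent{\bf(e)} \emph{Harmonic functions on a leaf.} Let $\tilde X\to X$ be the covering made of copies of $X^\pm$ arranged in a tree: each copy is attached to $m$ distinct copies along its circles $C_j$. We fix a root sheet $v_0$. On the sheet $v$ the fiber coordinate is $\phi_v(\zeta)$, where $\zeta$ is the coordinate of the root and $\phi_v$ is the reduced word read along the path to $v$. By the choice of $\zeta_0$, the leaf $\tilde X\times\{\zeta_0\}$ maps injectively into $b\mathcal B$. Put
\[
Y=\{z\in\tilde X:\psi(z,\zeta_0)<0\},\qquad\J_v=\J_{\phi_v}(\zeta_0),
\]
where $\psi=+\infty$ on $\{\sigma=0\}$. Let $Y_v$ be the part of $Y$ in the sheet $v$, and $\Delta_v$ the copy of $\Delta^\pm$ in that sheet.

Over $\Sigma_j$ the flat bundle is trivial. There we view $\sigma$ as a function $\sigma(z,\zeta)$, holomorphic in $z$. We scale it so that $|\sigma|\le1$ on $\Sigma_j\times S$. For some $\sigma_0>0$ we have $|\sigma|\ge\sigma_0$ on $\Delta^\pm\times S$, for all $j$. Choose $0<\sigma_1<\sigma_0$ with $\log\sigma_0/\log\sigma_1\le\kappa/(2\ell)$. Then choose $\eta$ so small that $\eta(|y|^2+|w|^2)<\frac14$, and hence $\psi<0$, on all the sets $(\Sigma_j\times S)\cap\{|\sigma|\ge\sigma_1\}$. Finally choose $t_0$, by Sard's theorem, so that $Y$ has smooth boundary.

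Let $H\ge0$ be harmonic on $Y$, and let $\mu_v=\min_{\Delta_v}H$. We claim that, if $L$ is large enough,
\begin{equation}\label{diverge}
\mu_{v_0}>0\quad\Longrightarrow\quad\sum_v\J_v^{-2s}\mu_v^2=\infty.
\end{equation}
Let $v,v'$ be adjacent across $C_j$. By symmetry we may suppose that $v$ is a copy of $X^+$. On the corresponding copy of $(\Sigma_j\setminus\Delta^+)\cap\{|\sigma|\ge\sigma_1\}$, the maximum principle gives
\[
H\ge\mu_v\Big(h_j-\frac{\log|\sigma|}{\log\sigma_1}\Big).
\]
By \eqref{hm}, $\mu_{v'}\ge\frac\kappa{2\ell}\mu_v$. By \eqref{contract}, each $v$ has at least $m/3$ children with $\J_{v'}\le C\J_v/L$. So the sheets at distance $k$ from the root contribute at least $\mu_{v_0}^2(C^{-1}m\ell^{-2}L^{2s})^k$ to the series. Now
\[
m\ell^{-2}L^{2s}\simeq L^{\theta-2c+2s}\log^{-4}L\to\infty,
\]
and \eqref{diverge} follows. From here on $L$ and $D$ are fixed.

\noindent{\bf(f)} \emph{Scaling.} Suppose that $B_0$ is $H^s$-regular. We let it act on $(n,0)$-forms, whose $L^2$ norm is biholomorphically invariant. A Cayley transform maps the root fiber to $\mathbb S=\{Z\in\C^d:\Im Z_d>|Z'|^2\}$ and $\zeta_0$ to $0$. Put $\tau_t(Z)=(\sqrt t\,Z',tZ_d)$. Fix an integer $\nu>s$, and let $e$ be the multiple of $(Z_d+i)^{-d-1-\nu}dZ$ which has norm $1$ on $\mathbb S$. Up to a constant, $e$ is a derivative of the Bergman kernel of $\mathbb S$. Pairing a holomorphic $L^2$ form with $e$ therefore gives a fixed multiple of its derivative $\di_{Z_d}^\nu$ at $(0,i)$.

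Let $G$ be a smooth compactly supported $(1,0)$-form on $\tilde X$. We multiply $G\wedge(\tau_t^{-1})^*e$ by a cut-off in $Z$ that equals $1$ near $0$, is independent of $t$, and has support so small that the support of the product injects into the bundle. This defines a smooth form $G_t$ on $\bar D$. As $t\to0$, the mass of $(\tau_t^{-1})^*e$ concentrates at $0$. Near $Z=0$, the fiber of $D$ over $z$ coincides with $\mathbb S$ if $z\in Y$, and it is empty if $z\notin\bar Y$. Hence, with a metric lifted from $X$,
\begin{equation}\label{packets}
\begin{gathered}
(G_t,G_t')\to(G,G')_{L^2(Y)},\qquad\limsup\|\dib G_t\|\le C\|\dib G\|_{L^2(Y)},\\
\|G_t\|_s\le C_Gt^{-s}.
\end{gathered}
\end{equation}
Here $C$ does not depend on $G$. The last bound is clear for integer exponents and follows in general by interpolation.

Take $0\le b\in C_c^\infty(\tilde X)$ equal to $1$ on a boundary arc of the component of $Y$ that contains $\Delta_{v_0}$. Let $u_t=B_0((\di b)_t)$. Along a sequence $t\to0$, the lifts $\tau_t^*u_t$ converge locally uniformly on $Y\times\mathbb S$ to a holomorphic $L^2$ form $u$. Pairing $u$ with $e$ in the fibers gives a holomorphic $1$-form $U\in L^2(Y)$. We have $(u_t,G_t)\to(U,G)_{L^2(Y)}$ when $G$ is supported in $Y$, and then for every $G$ by approximation and \eqref{packets}.

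We first identify $U$. The form $(\di b)_t-u_t$ is bounded in $L^2$ and orthogonal to the holomorphic forms. H\"ormander's estimate on $D$ gives $|((\di b)_t-u_t,G_t)|\le C\|\dib G_t\|$. In the limit,
\[
|(\di b-U,G)_{L^2(Y)}|\le C\|\dib G\|_{L^2(Y)}\qquad\text{for all }G.
\]
By the Riesz theorem there is $V\in L^2(\tilde X)$, vanishing off $Y$, such that $\di V=1_Y(\di b-U)$ on $\tilde X$. The norms of $\di$ and $\dib$ agree on compactly supported functions. Using cut-offs with bounded gradient which exhaust the tree, we get $V\in H^1(\tilde X)$.

The function $H=b-V$ satisfies $\di H=U$ on $Y$, so it is harmonic there. Both $\Im H$ and the negative part of $\Re H$ lie in $H^1(\tilde X)$ and vanish off $Y$. As $bY$ is smooth, they belong to $H_0^1(Y)$. Using them as test functions shows that they are zero. Thus $H\ge0$, and $\mu_{v_0}>0$ by the choice of $b$.

On all but finitely many sheets, $H=0$ for $|x|^2>\frac32$. On these sheets Poincar\'e's inequality gives $\mu_v^2\le C\|U\|^2_{L^2(Y_v)}$. By \eqref{diverge},
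\begin{equation}\label{infinite}
\sum_v\J_v^{-2s}\|U\|^2_{L^2(Y_v)}=\infty.
\end{equation}

We now bound the same sum from above. For a holomorphic function $\phi$ on $D$, interior estimates on Whitney balls give $\|\dist(\cdot,bD)^{\nu-s}\nabla^\nu\phi\|\le C\|\phi\|_s$ (cf.\ \cite{JK95}). Let $\mathcal V_v$ be the holomorphic field which, in the fiber coordinate of the sheet $v$, has the constant coefficient vector $\phi_v(\zeta_0)$. These fields and their derivatives are bounded on $\bar D$, uniformly in $v$. Fix a small ball $O\subset\subset\mathbb S$ about $(0,i)$, and finitely many compact sets $K_v\subset Y_v$.

For small $t$, the sets $K_v\times\tau_tO$ embed disjointly in $D$, and on them $\dist(\cdot,bD)\simeq-\rho_0\simeq t\J_v$. Moreover $t\,\tau_t^*\mathcal V_v$ converges locally uniformly to $c_v\di_{Z_d}$, with $|c_v|\simeq\J_v^{-1}$. The constants in these comparisons do not depend on $v$ or on the $K_v$. We apply the weighted estimate to $u_t$, multiply its square by $t^{2s}$, and let $t\to0$:
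\[
\sum_v\J_v^{2(\nu-s)}\J_v^{-2\nu}\|\di_{Z_d}^\nu u\|^2_{L^2(K_v\times O)}\le C\limsup t^{2s}\|u_t\|_s^2\le C'.
\]
The last inequality uses the $H^s$-regularity of $B_0$ and \eqref{packets}. By the mean value inequality, $\|U\|_{L^2(K_v)}\le C\|\di^\nu_{Z_d}u\|_{L^2(K_v\times O)}$. Exhausting the $Y_v$, we contradict \eqref{infinite}.
\end{proof}

\section{The Diederich-Fornaess index and the sharp range}\label{S5}
\begin{Def}
The \emph{index of $D$ in degree $q$} is the supremum of the $\eta\in(0,1)$ with the following property: for some smooth defining function $\rho$, the sum of the $q$ smallest eigenvalues of $\di\dib(-(-\rho)^\eta)$ is non-negative in $D$ near $bD$.
\end{Def}
For $q=1$ this is the Diederich-Fornaess index. The condition is the first of the two imposed in \cite{PZ14}; the second one, which involves $\mathcal E_{s,g}$, is dropped.

\begin{Thm}\label{main}
Let $n\ge2$ and $0<\delta<1$. In {\rm(i)} and {\rm(ii)}, let $D\subset\subset\C^n$ be a smooth $q$-pseudoconvex domain whose index in degree $q$ is at least $\delta$.

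{\rm(i)} For $q\le k\le n$, $B_{k-1}$ and $N_k$ are $H^s$-regular if $0\le s\le\frac\delta{2(1-\delta)}$.

{\rm(ii)} For $k\ge n-1$, they are also $H^s$-regular if $0\le s<\frac\delta{1-\delta}-\frac12$.

{\rm(iii)} If $s>\max\big\{\frac\delta{2(1-\delta)},\,\frac\delta{1-\delta}-\frac{n-1}2\big\}$, there is a smooth bounded pseudoconvex domain of $\C^n$, with Diederich-Fornaess index greater than $\delta$, on which $B_0$ is not $H^s$-regular.

In particular, \eqref{s2} and \eqref{sn} hold.
\end{Thm}
\begin{proof}
Put $c=\frac\delta{1-\delta}$.

\noindent{\bf(a)} We show that $[0,c)\subset I_q$. For $q=1$ the computation is due to Liu and Yum (\cite{L19}, \cite{Y}). Let $\eta,\rho$ be as in the definition, and write $N=N_\rho$ and $\gamma=\omega_\rho$. Repeated indices are summed.

For $X\in\Nu_p$ we have $\rho_{j\bar k}X^j=-\gamma(X)\rho_{\bar k}$. Differentiating $\rho_{\bar k}\bar N^k=1$ gives $\rho_{\bar k}\bar X(\bar N^k)=-\rho_{\bar k\bar l}\bar N^k\bar X^l$. Therefore
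\begin{equation}\label{theta}
\Theta_\gamma(X,X)=-\Re\big(\rho_{j\bar k\bar l}X^j\bar X^k\bar N^l+\gamma(X)\rho_{\bar k\bar l}\bar X^k\bar N^l\big).
\end{equation}
Let $p_t=p-\frac t2N(p)$, so that $\rho(p_t)=-t+O(t^2)$. Let $X_t=X+t\mu N(p)$ with $\mu\in\C$. At $p_t$ we have $X_t\rho=t\kappa+O(t^2)$, where
\[
\kappa=\mu-\tfrac12\rho_{jl}X^jN^l+\tfrac12\gamma(X).
\]
Taylor's formula and \eqref{theta} give, at $p_t$,
\begin{multline*}
\rho_{j\bar k}X_t^j\bar X_t^k+(1-\eta)\frac{|X_t\rho|^2}{-\rho}\\
=t\Big(\Theta_\gamma(X,X)+|\gamma(X)|^2-2\Re\big(\gamma(X)\bar\kappa\big)+(1-\eta)|\kappa|^2\Big)+O(t^2).
\end{multline*}
The left side is $\eta^{-1}(-\rho)^{1-\eta}\,\di\dib(-(-\rho)^\eta)(X_t,X_t)$. We choose $\mu$ so that $\kappa=\gamma(X)/(1-\eta)$. The coefficient of $t$ becomes $\Theta_\gamma(X,X)-\frac\eta{1-\eta}|\gamma(X)|^2$.

Let $X$ run through an orthonormal basis of a $q$-dimensional $V\subset\Nu_p$. Since $N(p)\perp V$, the vectors $X_t$ are orthonormal up to $O(t^2)$. Summing, we obtain
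\[
\tr_V\Big(\Theta_\gamma-\frac\eta{1-\eta}\gamma\otimes\bar\gamma\Big)\ge0.
\]
By \eqref{gauge}, the form $\frac\eta{1-\eta}\gamma$ agrees on $T^{1,0}bD$ with a twist whose first component is $\frac\eta{1-\eta}$. So \eqref{weak} gives $[0,\frac\eta{1-\eta})\subset I_q$. Now let $\eta$ tend to the index.

\noindent{\bf(b)} The interval $I_q$ is open and contains $[0,c)$, so its length is greater than $c$. Theorem~\ref{interval} gives (i).

For (ii), note that the hypotheses in degree $q$ imply those in degree $n-1$. If $c\le1$, (ii) is contained in (i). If $c>1$, Corollary~\ref{reflect} shows that $I_{n-1}$ has length at least $2c-1$, and Theorem~\ref{interval} applies again.

\noindent{\bf(c)} For (iii), we apply Proposition~\ref{example} with some $c'>c$ close to $c$. By \cite[Theorem 1.1]{Y}, the Diederich-Fornaess index of a smooth bounded pseudoconvex domain is the supremum of the $\eta$ for which some defining function satisfies $\Theta_{\omega_\rho}\ge\frac\eta{1-\eta}\omega_\rho\otimes\bar\omega_\rho$ on every $\Nu_p$. (The form $\omega$ of \cite{Y} is our $-\omega_\rho$, and $\dib\omega(L,\bar L)$ there is our $\Theta_{\omega_\rho}(L,L)$.) By \eqref{DFb}, the index of our domain is at least $\frac{c'}{1+c'}>\delta$.
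\end{proof}

\begin{Rem}\label{open}
Two questions are not settled here. For $n\ge3$ and $\delta>1-\frac1n$, Theorem~\ref{main} gives only
\[
\frac\delta{2(1-\delta)}\le s_n(\delta)\le\frac\delta{1-\delta}-\frac{n-1}2.
\]
For $n=2$ and $\delta>\frac12$, we do not know whether regularity always holds at the endpoint $s=s_2(\delta)$. For $\delta\le1-\frac1n$ it does hold at $s=s_n(\delta)$, by (i).
\end{Rem}

\end{document}
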